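\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Restricted quantum unique ergodicity on rational geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke--Maass form with large spectral parameter on the modular surface or on a compact Shimura curve. We prove unconditionally, along the full sequence of forms, that the Neumann data of $\psi$ equidistribute on every closed geodesic. The asymptotic density is an explicit function of the Hecke eigenvalues. By amplification we obtain the same conclusion for the Dirichlet data once the tangential frequency $\xi$ is weighted by $|1-\xi^2|^\sigma$ with any $\sigma>1/6$. The result on Neumann data extends to rational totally geodesic surfaces in congruence hyperbolic $3$-manifolds.
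\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold of finite volume, and let $\psi_j$ be Laplace eigenfunctions on $M$ that equidistribute in phase space. The problem of restricted quantum unique ergodicity asks whether the Dirichlet data $\psi_j|_H$ and the Neumann data $\partial_{\mathbf n}\psi_j|_H$ equidistribute on a fixed hypersurface $H$. For compact $M$ with ergodic geodesic flow, and $H$ satisfying an asymmetry condition, Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} proved restricted equidistribution along a subsequence of density one. For the full sequence, Christianson, Toth and Zelditch \cite{CTZ} showed that equidistribution on $M$ determines the limit of the sum
\begin{equation}\label{eq:cauchy}
 \big\langle Q(1+h^2\Delta_H)\psi_j,\psi_j\big\rangle_H+\big\langle Q\,h\partial_{\mathbf n}\psi_j,h\partial_{\mathbf n}\psi_j\big\rangle_H ,
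\end{equation}
where $h^{-2}$ is the eigenvalue and $Q$ is a test operator on $H$. Two difficulties remain. First, \eqref{eq:cauchy} does not say how the mass is divided between the two terms. Second, the symbol $1-|\xi|^2$ of $1+h^2\Delta_H$ suppresses the glancing waves, which travel almost tangentially to $H$.

For Hecke--Maass forms on congruence surfaces, equidistribution in phase space is a theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}. Young conjectured an asymptotic formula for their mass on segments of the imaginary axis in the modular surface \cite[Conjecture 1.1]{Y1}. He later proposed a version for other vertical geodesics, in which the main term depends on the arithmetic of the geodesic \cite[Conjecture 1.3]{Y2}. Sun and Zhang proved the first conjecture for almost all forms \cite{SZ1}, and for all forms under the generalized Lindel\"of hypothesis \cite{SZ2}. As reported in \cite{SZ2}, Humphries presented in a 2024 lecture a treatment of closed geodesics, also under the Lindel\"of hypothesis.

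The unconditional asymptotics and lower bounds for individual forms that we know of concern \emph{mirrors}, that is, geodesics fixed by a reflection of the surface. On a mirror one of the two terms in \eqref{eq:cauchy} vanishes by parity. Ghosh, Reznikov and Sarnak \cite{GRS1,GRS2} and Jang and Jung \cite{JJ} obtained lower bounds for restrictions to mirrors, and Zenz \cite{Zenz} showed that an even form has $\gg t^{1/6-\epsilon}$ sign changes on fixed segments of the imaginary axis. A surface has only finitely many mirrors, and none of the closed geodesics of the modular surface is one.

In this paper we separate the two terms of \eqref{eq:cauchy} on every closed geodesic, and we lower the order of vanishing required at the glancing frequency from $1$ to $1/6+\epsilon$. Let $X=\Gamma\backslash\BH^2$ be the surface attached to a maximal order in an indefinite quaternion algebra $B$ over $\BQ$. We call a geodesic $\ell\subset\BH^2$ \emph{rational} if the reflection $r$ in $\ell$ is given by an element of $B^\times$. The rational geodesics are the lifts of closed geodesics together with, for the modular surface, the geodesics joining two cusps. Let $\psi$ be a real Hecke--Maass form with mean square $1$. Both $\psi$ and $\psi\circ r$ live on the finite cover $Y=(\Gamma\cap r\Gamma r^{-1})\backslash\BH^2$, and we put
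\begin{equation}\label{eq:defc}
 c(\psi)=\frac1{\vol(Y)}\int_Y\psi(z)\psi(rz)\,dz .
\end{equation}
This is a normalized Hecke eigenvalue, which we compute in Lemma \ref{lem:c}. We parametrize $\ell$ by arc length and write
\[
 u(s)=\psi(\ell(s)),\qquad v(s)=t^{-1}\partial_{\mathbf n}\psi(\ell(s)),
\]
where $t$ is the spectral parameter of $\psi$. Precise definitions are in \S\ref{sec:notation}.

\begin{theorem}\label{thm:main}
Fix a rational geodesic $\ell$ and a real function $b\in C_c^\infty(\BR)$. The following hold as $t\to\infty$ through all Hecke--Maass forms $\psi$ on $X$.
\begin{enumerate}[(1)]
\item We have
\[
 \int_\BR b(s)^2v(s)^2\,ds=\frac{1-c(\psi)}2\,\|b\|_2^2+o(1).
\]
\item Let $F$ be a continuous function on $\BR$ with $F(\xi)\ll|1-\xi^2|^\sigma$ for some $\sigma>1/6$. Then
\[
 \frac1{2\pi}\int_\BR F\Big(\frac\nu t\Big)|\widehat{bu}(\nu)|^2\,d\nu
 =(1+c(\psi))\,\|b\|_2^2\int_{-1}^1\frac{F(\xi)\,d\xi}{\pi\sqrt{1-\xi^2}}+o(1).
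\]
\end{enumerate}
\end{theorem}

Part (1) settles restricted quantum unique ergodicity for Neumann data on rational geodesics. The density does not in general converge. For example, on the closed geodesic of the modular surface with endpoints $(1\pm\sqrt5)/2$ we have $c(\psi)=\pm\sqrt5\,\lambda_\psi(5)/6$, and the numbers $\lambda_\psi(5)$ accumulate at every point of $[-2,2]$ by a theorem of Sarnak \cite{Sar}.

For Dirichlet data, the full conjecture would be part (2) with $F=1$. We do not prove this case. We do obtain the inequality in one direction, with the predicted constant.

\begin{corollary}\label{cor:mass}
Let $I$ be a fixed segment of a rational geodesic. Then
\[
 (1+c(\psi))|I|+o(1)\le\int_I\psi^2\,ds\ll_\epsilon t^{1/6+\epsilon}.
\]
In particular, once $t$ is large, either $\psi$ vanishes identically on $\ell$ or $\int_I\psi^2\,ds\ge|I|/20$.
\end{corollary}

The upper bound is a by-product of the proof. For other upper bounds see \cite{Mar,Ali}, and \cite{GRS1} for the essentially optimal one on the imaginary axis. Combining Theorem \ref{thm:main} with the correlation argument of Zenz extends his theorem to all rational geodesics.

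\begin{corollary}\label{cor:signs}
Let $I$ be a fixed segment of a rational geodesic $\ell$. If $t$ is large and $\psi$ does not vanish identically on $\ell$, then $\psi$ has $\gg_\epsilon t^{1/6-\epsilon}$ sign changes on $I$.
\end{corollary}

The argument that separates the Dirichlet and Neumann data works in every dimension.

\begin{theorem}\label{thm:general}
Let $\Gamma$ be a lattice in the isometry group of $\BH^n$, where $n\ge2$. Let $H\subset\BH^n$ be a hyperplane whose reflection $r$ satisfies $[\Gamma:\Gamma\cap r\Gamma r^{-1}]<\infty$. Let $\psi_j$ be real eigenfunctions on $\Gamma\backslash\BH^n$ with mean square $1$ and eigenvalues $h_j^{-2}\to\infty$, and suppose that they equidistribute in phase space. Define $c(\psi_j)$ by \eqref{eq:defc}. Then for every nonnegative $w\in C_c^\infty(H)$,
\begin{align*}
 \int_Hw\,(h_j\partial_{\mathbf n}\psi_j)^2&=\frac{1-c(\psi_j)}n\int_Hw+o(1),\\
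 \int_Hw\,\psi_j^2&\ge(1+c(\psi_j))\int_Hw+o(1).
\end{align*}
\end{theorem}

The condition on $r$ holds when $\Gamma$ is an arithmetic lattice defined by a quadratic form and $H$ is the orthogonal complement of a rational vector. For Hecke--Maass forms on congruence hyperbolic $3$-manifolds, Shem-Tov and Silberman \cite{SS} proved that the microlocal lifts equidistribute, so Theorem \ref{thm:general} is unconditional in that case.

\subsection{Outline of the paper}
Section \ref{sec:notation} fixes notation and evaluates $c(\psi)$. In \S\ref{sec:amp} we bound the glancing part of $u$ by the amplification method of Iwaniec and Sarnak \cite{IS}, using the decomposition in frequency along the geodesic due to Marshall \cite{Mar}. A loss of $t^\epsilon$ would destroy the asymptotic formula, so the length of the amplifier and all losses are made to depend only on the angle of incidence. We then deduce Theorem \ref{thm:main} and its corollaries from Theorem \ref{thm:general} and Propositions \ref{prop:I} and \ref{prop:dirichlet}.

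Theorem \ref{thm:general} and Proposition \ref{prop:dirichlet} are proved in \S\ref{sec:reflection}. The point is that $\ell$ becomes a mirror on $Y$, and that the even and odd parts of $\psi$ on $Y$ equidistribute separately. We show this by the ergodicity argument that Zelditch \cite{Zel} used for off-diagonal matrix elements. We then apply to each part the Rellich identity, as in \cite{CTZ,JJ}. Proposition \ref{prop:I} is proved in \S\ref{sec:glancing}.

\section{Notation}\label{sec:notation}

Implied constants may depend on $X$, $\ell$, the test functions, and the parameters $\epsilon,\delta,A$. They never depend on $\psi$. The exponent $A$ may be taken arbitrarily large.

\subsection{Quaternion algebras}
Let $B$ be an indefinite quaternion algebra over $\BQ$ with discriminant $D$ and reduced norm $\nrd$. We allow $B=M_2(\BQ)$, in which case $D=1$. We identify $B\otimes\BR$ with $M_2(\BR)$. The group $\GL_2(\BR)$ acts isometrically on the upper half-plane $\BH^2$, a matrix of negative determinant acting by the M\"obius transformation of $\bar z$. Let $\cO\subset B$ be a maximal order, and put
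\[
 \cO(m)=\{\gamma\in\cO\mid\nrd\gamma=m\},\qquad\Gamma=\cO(1)/\{\pm1\},\qquad X=\Gamma\backslash\BH^2 .
\]

\subsection{Hecke operators and Maass forms}
For $m\ge1$ prime to $D$, let
\[
 T_mf(z)=m^{-1/2}\sum_{\gamma\in\cO(1)\backslash\cO(m)}f(\gamma z).
\]
These operators are self-adjoint and satisfy $T_mT_{m'}=\sum_{d\mid(m,m')}T_{mm'/d^2}$. A Hecke--Maass form is a real function $\psi$ on $X$, cuspidal if $D=1$, such that
\[
 \Delta\psi+(\tfrac14+t^2)\psi=0,\qquad T_m\psi=\lambda_\psi(m)\psi,\qquad\int_X\psi^2=\vol(X).
\]
We assume that $t\ge2$. We also assume that $\psi$ is even or odd under each element of the normalizer of $\cO$ in $B^\times$, which is automatic by strong multiplicity one.

\subsection{Rational geodesics}
Let $\ell$ be a rational geodesic. We scale its reflection $r$ to be a primitive element of $\cO$. Then $r$ has trace zero, and $r^2=N$ is a positive integer. The algebra $E=\BQ[r]$ is a real quadratic field if $\ell$ projects to a closed geodesic, and is $\BQ\times\BQ$ if $\ell$ joins two cusps. Every closed geodesic arises, because the reflection in the axis of a hyperbolic element $\gamma\in\cO(1)$ is given by $\gamma-\gamma^{-1}$. After changing the identification of $B\otimes\BR$ with $M_2(\BR)$, we may assume that $\ell(s)=ie^s$, so that $r$ is diagonal.

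For $p\nmid D$, let $\omega_p$ be the spherical function on the $(p+1)$-regular tree given by
\[
 \omega_p(0)=1,\qquad\omega_p(1)=\frac{\sqrt p\,\lambda_\psi(p)}{p+1},\qquad
 p\,\omega_p(k+1)=\sqrt p\,\lambda_\psi(p)\,\omega_p(k)-\omega_p(k-1).
\]

\begin{lemma}\label{lem:c}
We have
\[
 c(\psi)=\varepsilon\prod_{p^k\|N,\ p\nmid D}\omega_p(k),
\]
where $\varepsilon=\pm1$ is the sign of $\psi$ under an element of $\cO(-(N,D))$. If $N\mid D$, then $\psi\circ r=\varepsilon\psi$. Otherwise $|c(\psi)|\le0.946$.
\end{lemma}

\begin{proof}
Folding \eqref{eq:defc} down to $X$ gives $c(\psi)=\langle S\psi,\psi\rangle/\vol(X)$, where $S\psi(z)$ is the average of $\psi(\gamma z)$ over $\cO(1)\backslash\cO(1)r\cO(1)$. By elementary divisors and strong approximation, this double coset consists of all primitive elements of $\cO(-N)$. Primitivity forces $p^2\nmid N$ for $p\mid D$. Hence these elements are the products of one fixed element of $\cO(-(N,D))$, which normalizes $\cO$, with the primitive elements of norm $N/(N,D)$. Averaging over the latter is the composition, over the primes $p\nmid D$ with $p^k\|N$, of the averages over spheres of radius $k$ in the Hecke trees. This proves the formula and the claim for $N\mid D$.

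If $N\nmid D$, the product is not empty. The Kim--Sarnak bound \cite{KS} states that $|\lambda_\psi(p)|\le p^\theta+p^{-\theta}$ with $\theta=7/64$. It applies to all $D$ by the Jacquet--Langlands correspondence. Thus $|\omega_p|$ is dominated by the positive spherical function with parameter $\theta$, which decreases with $k$. For $k\ge1$ we obtain
\[
 |\omega_p(k)|\le\frac{p^\theta+p^{-\theta}}{p^{1/2}+p^{-1/2}}\le\frac{2^\theta+2^{-\theta}}{2^{1/2}+2^{-1/2}}<0.946 .\qedhere
\]
\end{proof}

\subsection{Fourier transforms}
On $\BR$ we write $\widehat f(\nu)=\int f(s)e^{-i\nu s}ds$. Let $P(z,x)=\operatorname{Im}(z)/|z-x|^2$ be the Poisson kernel of $\BH^2$. It satisfies $P(g^{-1}z,x)=P(z,gx)|g'(x)|$ for $g\in\SL_2(\BR)$. The spherical function is
\begin{equation}\label{eq:spherical}
 \varphi_\tau(z,z')=\frac1\pi\int_\BR P(z,x)^{1/2+i\tau}P(z',x)^{1/2-i\tau}\,dx=\varphi_{-\tau}(z,z').
\end{equation}
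A point-pair invariant $k$ is recovered from its Selberg transform $\widetilde k$ by
\begin{equation}\label{eq:inversion}
 k(z,z')=\frac1{2\pi}\int_0^\infty\widetilde k(\tau)\varphi_\tau(z,z')\,\tau\tanh(\pi\tau)\,d\tau .
\end{equation}
See \cite{Hel,Iw} for these facts.

\subsection{Semiclassical measures}\label{sec:semi}
We use the semiclassical calculus of \cite{Zw}. Let $\mu$ be the Liouville measure on $S^*\BH^n$, normalized as the product of the volume with the probability measure $d\varsigma$ on each unit sphere. Let $f_j$ be bounded in $L^2_{\mathrm{loc}}(\BH^n)$ and satisfy $(h_j^2\Delta+1)f_j=0$, where $h_j\to0$. For a constant $\alpha\ge0$, we say that $f_j$ has semiclassical measure $\alpha\mu$ if
\[
 \langle\Op_{h_j}(a)f_j,f_j\rangle\to\alpha\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(T^*\BH^n).
\]
By elliptic regularity, the same limit then holds for semiclassical differential operators with compactly supported coefficients. Eigenfunctions of mean square $1$ on $\Gamma\backslash\BH^n$ \emph{equidistribute in phase space} if their lifts have semiclassical measure $\mu$. The arithmetic quantum unique ergodicity theorem \cite[Theorem 1.4]{Lin}, together with \cite{Sou} when $D=1$, states that Hecke--Maass forms on $X$ have this property as $t\to\infty$.

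\section{Amplification and main theorem}\label{sec:amp}

\subsection{Amplification inequality}
Fix an even function $W\ge0$ on $\BR$ with $W(0)=1$ and $\widehat W\in C_c^\infty(-1,1)$. Let $k$ be the point-pair invariant with
\[
 \widetilde k(\tau)=W(\tau-t)+W(\tau+t).
\]
It is real, it vanishes at distances greater than $1$, and $\widetilde k(t)\ge1$. For $\phi\in L^2(\BR)$ and $g\in\SL_2(\BR)$, define
\[
 f_\phi(z)=\int_\BR b(s)\phi(s)k(z,ie^s)\,ds,\qquad I(\phi,g)=\int_{\BH^2}f_\phi(gz)\overline{f_\phi(z)}\,dz .
\]
There is a compact set $\Omega\subset\SL_2(\BR)$, depending only on $b$, outside which $I(\phi,\cdot)$ vanishes.

\begin{proposition}\label{prop:amp}
Let $\cT$ be a finite real linear combination of the $T_m$. Write $\cT\psi=\lambda_\cT\psi$ and $\cT^2=\sum_my_mT_m$. Then
\[
 \lambda_\cT^2\,|\langle bu,\phi\rangle|^2\ll\sum_m\frac{|y_m|}{\sqrt m}\sum_{\gamma\in\cO(m)}|I(\phi,\gamma/\sqrt m)| .
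\]
\end{proposition}

\begin{proof}
Let $G(z)=\sum_{\gamma\in\Gamma}f_\phi(\gamma z)$, which has compact support on $X$. Unfolding gives $\langle\psi,G\rangle_X=\widetilde k(t)\langle bu,\phi\rangle$. Since $\cT$ is self-adjoint, the Cauchy--Schwarz inequality yields
\[
 \lambda_\cT^2\,|\langle bu,\phi\rangle|^2\le|\langle\psi,\cT G\rangle_X|^2\le\vol(X)\sum_my_m\langle T_mG,G\rangle_X .
\]
A second unfolding shows that $\langle T_mG,G\rangle_X=m^{-1/2}\sum_{\gamma\in\cO(m)/\{\pm1\}}I(\phi,\gamma/\sqrt m)$.
\end{proof}

\subsection{The amplifier}\label{sec:amplifier}
We take the amplifier of \cite{IS}. Let $L>D$ be large. For a prime $p\in[L,2L]$, put $m_p=p$ if $|\lambda_\psi(p)|\ge1/2$, and $m_p=p^2$ otherwise. The relation $\lambda_\psi(p^2)=\lambda_\psi(p)^2-1$ shows that $|\lambda_\psi(m_p)|\ge1/2$ in both cases. Set
\[
 \cT=\sum_{L\le p\le2L}\lambda_\psi(m_p)^{-1}T_{m_p}.
\]
Then $\lambda_\cT\gg L/\log L$. By the Hecke relations, $y_1\ll L$. There are $O(L^2)$ other indices $m$ with $y_m\ne0$, and each of them satisfies
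\begin{equation}\label{eq:ym}
 y_m\ll1,\qquad L^2\le m\le16L^4 .
\end{equation}

\subsection{Counting Hecke returns}
Let $M(m,\kappa)$ be the number of $\gamma\in\cO(m)$ such that $\gamma/\sqrt m$ lies in $\Omega$ and has both off-diagonal entries at most $\kappa$ in absolute value.

\begin{lemma}\label{lem:count}
For $0<\kappa\le1/2$ we have $M(m,\kappa)\ll m^\epsilon(1+\kappa^2m)$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_++\gamma_-$, where $\gamma_\pm=(\gamma\pm r\gamma r^{-1})/2$. These are the diagonal and antidiagonal parts of $\gamma$, and $\gamma_+\in E$. Since $r^{-1}=r/N$, we have $2N\gamma_\pm\in\cO$. Hence $\gamma_-$ lies in a fixed lattice in the plane of antidiagonal matrices. Its entries are at most $\kappa\sqrt m$, so it takes $O(1+\kappa^2m)$ values.

Fix $\gamma_-$. Then $\nrd\gamma_+=m-\nrd\gamma_-$ is determined and lies in $[3m/4,5m/4]$. Thus $2N\gamma_+$ is an integer of $E$ with a prescribed nonzero norm of size $O(m)$, and both of its real embeddings are $O(\sqrt m)$. By the divisor bound it generates one of $O(m^\epsilon)$ ideals. The unit group of $E$ has rank at most one, so each of these ideals has $O(\log2m)$ generators of that size.
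\end{proof}

\subsection{Proof of the main theorem}
For $1\le\beta\le2t$, let
\[
 S_\beta=\{\nu\ge0\mid\beta\le1+|\nu-t|<2\beta\}.
\]
The frequencies $\nu<t$ in $S_\beta$ come from waves that cross $\ell$ at an angle of about $(\beta/t)^{1/2}$. The following estimates are proved in \S\ref{sec:glancing}.

\begin{proposition}\label{prop:I}
Let $\|\phi\|_2=1$ and $g\in\Omega$.
\begin{enumerate}[(1)]
\item If $\widehat\phi$ vanishes outside $S_\beta$, then $I(\phi,g)\ll(t/\beta)^{1/2}$.
\item Fix $0<\delta<1/4$ and put $\kappa=(\beta/t)^{1/2-\delta}$. There is a constant $C=C(b,\delta)$ with the following property. If $\widehat\phi$ vanishes outside $S_\beta$, if $t/\beta\ge C$, and if an off-diagonal entry of $g$ exceeds $C\kappa$ in absolute value, then $I(\phi,g)\ll t^{-A}$.
\item If $\widehat\phi$ vanishes outside $[R,2R]$ with $R\ge2t$, then $I(\phi,g)\ll R^{-A}$.
\end{enumerate}
\end{proposition}

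\begin{lemma}\label{lem:shell}
For $1\le\beta\le2t$ and $R\ge2t$ we have
\[
 \int_{S_\beta}|\widehat{bu}(\nu)|^2d\nu\ll(t/\beta)^{1/6+\epsilon},\qquad\int_R^{2R}|\widehat{bu}(\nu)|^2d\nu\ll R^{-A}.
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound $|\langle bu,\phi\rangle|^2$ for $\phi$ as in Proposition \ref{prop:I}. First apply Proposition \ref{prop:amp} with $\cT=T_1$. As $\cO(1)\cap\Omega$ is finite, Proposition \ref{prop:I}(3) gives the second estimate. Proposition \ref{prop:I}(1) gives the first estimate when $t/\beta$ is bounded.

Now suppose that $t/\beta$ is large. Let $\kappa$ be as in Proposition \ref{prop:I}(2), and use the amplifier of \S\ref{sec:amplifier} with $L=\kappa^{-2/3}$. Since $L\le t$, only $t^{O(1)}$ elements $\gamma$ occur in Proposition \ref{prop:amp}. Those not counted by $M(m,C\kappa)$ therefore contribute $O(t^{-A})$ in total. For the remaining ones, Lemma \ref{lem:count} and \eqref{eq:ym} give
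\[
 \sum_m\frac{|y_m|}{\sqrt m}M(m,C\kappa)\ll L^\epsilon\big(L+L^2(L^{-1}+\kappa^2L^2)\big)\ll L^{1+\epsilon}.
\]
We bound each of their integrals by Proposition \ref{prop:I}(1) and divide by $\lambda_\cT^2$. The result is
\[
 |\langle bu,\phi\rangle|^2\ll(t/\beta)^{1/2}L^{-1+2\epsilon}\ll(t/\beta)^{1/6+\delta+\epsilon}.
\]
Both $\delta$ and $\epsilon$ may be taken arbitrarily small, which completes the proof.
\end{proof}

Since $bu$ is real, the same bounds hold at negative frequencies. Summing over dyadic $\beta$ and $R$, we find that for each fixed integer $j\ge0$,
\begin{equation}\label{eq:sobolev}
 \|(t^{-1}\partial_s)^j(bu)\|_2^2\ll t^{1/6+\epsilon}.
\end{equation}

The main term comes from the next proposition, which is proved in \S\ref{sec:reflection}. We write a unit covector at $y\in H$ as $(\xi_0,\eta)$, where $\xi_0$ is its normal component and $\eta\in T_y^*H$. Thus $\xi_0^2=1-|\eta|^2$.

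\begin{proposition}\label{prop:dirichlet}
In the setting of Theorem \ref{thm:general}, put $u_j=\psi_j|_H$ and $\Lambda=1+h_j^2\Delta_H$. Let $Q$ be a semiclassical differential operator on $H$ with compactly supported coefficients and principal symbol $q$. Then
\[
 \langle Q\Lambda u_j,u_j\rangle_H=(1+c(\psi_j))\int_H\int_{S^{n-1}}q(y,\eta)\,\xi_0^2\,d\varsigma\,dy+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $h=(1/4+t^2)^{-1/2}$, so that $ht=1+O(h^2)$. By \S\ref{sec:semi}, the hypotheses of Theorem \ref{thm:general} hold with $n=2$ and $H=\ell$. This gives part (1).

For part (2), define a positive measure $\mu_\psi$ on $\BR$ by
\[
 \mu_\psi(F)=\frac1{2\pi}\int_\BR F(\nu/t)|\widehat{bu}(\nu)|^2d\nu .
\]
Let $\mu_0$ be the measure $d\xi/(\pi\sqrt{1-\xi^2})$ on $[-1,1]$, which is the distribution of $\eta$ under $d\varsigma$ when $n=2$. We must show that
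\begin{equation}\label{eq:goal}
 \mu_\psi(F)=(1+c(\psi))\|b\|_2^2\,\mu_0(F)+o(1).
\end{equation}

Suppose first that $F(\xi)=(1-\xi^2)q(\xi)$ for a polynomial $q$. With $D_s=-i\partial_s$, we have $\mu_\psi(F)=\langle bF(D_s/t)b\,u,u\rangle$. The difference
\[
 bF(D_s/t)b-b\,q(hD_s)\,b\,\Lambda
\]
is $h$ times a differential operator in $hD_s$ whose coefficients are bounded and supported in $\supp b$. We apply \eqref{eq:sobolev} with a cutoff equal to $1$ near $\supp b$, and see that this difference contributes $O(ht^{1/6+\epsilon})=o(1)$. Proposition \ref{prop:dirichlet} with $Q=b\,q(hD_s)\,b$ now gives \eqref{eq:goal}.

For general $F$, choose $\sigma'$ with $1/6<\sigma'<\min(\sigma,1)$. If $|\xi|\le2$ and $t|\xi|\in S_\beta$, then $|1-\xi^2|\ll\beta/t$. Hence Lemma \ref{lem:shell} gives
\begin{equation}\label{eq:uniform}
 \int_{-2}^2|1-\xi^2|^{\sigma'}d\mu_\psi(\xi)\ll\sum_{\beta=2^j\le2t}(\beta/t)^{\sigma'-1/6-\epsilon}\ll1,
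\end{equation}
uniformly in $\psi$. Given $\epsilon_0>0$, there is a polynomial $q$ such that
\[
 |F(\xi)-(1-\xi^2)q(\xi)|\le\epsilon_0|1-\xi^2|^{\sigma'}\qquad\text{for }|\xi|\le2 .
\]
To find it, first cut $F$ off in a small neighborhood of $\pm1$, which is admissible because $\sigma'<\sigma$. Then divide by $1-\xi^2$ and apply the Weierstrass approximation theorem, using $\sigma'<1$. By \eqref{eq:uniform}, replacing $F$ with $(1-\xi^2)q$ changes the contribution of $[-2,2]$ to each side of \eqref{eq:goal} by $O(\epsilon_0)$. Both functions grow polynomially, so the range $|\xi|\ge2$ contributes $o(1)$ by Lemma \ref{lem:shell}. Letting $t\to\infty$ and then $\epsilon_0\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:mass}]
The lower bound follows from Theorem \ref{thm:general} on approximating the indicator function of $I$ from below. The upper bound is \eqref{eq:sobolev} with $j=0$. By Lemma \ref{lem:c}, either $1+c(\psi)\ge0.054$, or $\psi\circ r=-\psi$. In the second case $\psi$ vanishes on $\ell$.
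\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:signs}]
As in \cite{Zenz}, we combine a negative correlation at the scale of the wavelength with a sup-norm bound. Choose a nonzero $b\ge0$ supported in the interior of $I$. The function $F(\xi)=1+\cos\pi\xi$ satisfies $F(\xi)\ll|1-\xi^2|^2$. Moreover $\mu_0(F)=1+J_0(\pi)$, and the Bessel function satisfies $J_0(\pi)<-0.3$. By \eqref{eq:goal} and the lower bound in Theorem \ref{thm:general},
\[
 \int_\BR(bu)(s)\,(bu)(s+\pi/t)\,ds=\mu_\psi(F)-\|bu\|_2^2\le(1+c(\psi))J_0(\pi)\|b\|_2^2+o(1).
\]
Since $\psi$ does not vanish on $\ell$, we have $1+c(\psi)\ge0.054$. The integral is therefore bounded above by a negative constant when $t$ is large. Iwaniec and Sarnak \cite{IS} proved that $\|\psi\|_\infty\ll t^{5/12+\epsilon}$, so the integrand is negative on a set of measure $\gg t^{-5/6-2\epsilon}$. Every point of this set lies within $\pi/t$ of a sign change of $u$ in $I$. Hence there are $\gg t^{1/6-2\epsilon}$ sign changes.
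\end{proof}

\section{Reflections and Cauchy data}\label{sec:reflection}

In this section we prove Theorem \ref{thm:general} and Proposition \ref{prop:dirichlet}. Put $\Gamma'=\Gamma\cap r\Gamma r^{-1}$ and $Y=\Gamma'\backslash\BH^n$. The reflection $r$ normalizes $\Gamma'$, so it acts isometrically on $Y$. Consequently $\psi_j$ and $\psi_j\circ r$ both have mean square $1$ on $Y$, and $|c(\psi_j)|\le1$. It is enough to prove both results along subsequences, so we assume that $c(\psi_j)\to c$. We often omit the index $j$.

\subsection{Even and odd parts}

\begin{lemma}\label{lem:parts}
The functions $\psi^\pm=(\psi\pm\psi\circ r)/2$ have semiclassical measures $\frac{1\pm c}2\mu$.
\end{lemma}

\begin{proof}
Write $\psi'=\psi\circ r$. Since $r$ is an isometry, $\psi'$ has semiclassical measure $\mu$, as $\psi$ does. Any subsequence has a further subsequence along which
\[
 \langle\Op_h(a)\psi,\psi'\rangle\to\int a\,d\mu'\qquad\text{for all }a\in C_c^\infty(T^*\BH^n),
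\]
where $\mu'$ is a complex Radon measure. This follows by polarization from the existence of semiclassical measures for linear combinations of $\psi$ and $\psi'$. These combinations are eigenfunctions with the same eigenvalue, so their semiclassical measures are positive and invariant under the geodesic flow \cite[Chapter 5]{Zw}. Hence $\mu'$ is invariant under the flow, and positivity gives $|\mu'|\le\mu$. It is also $\Gamma'$-invariant.

Therefore $\mu'=\varrho\mu$, where $\varrho$ is a bounded flow-invariant function on $\Gamma'\backslash S^*\BH^n$. The quotient $Y$ is connected and has finite volume, so its geodesic flow is ergodic. It follows that $\varrho$ is constant.

To identify the constant, let $\chi\in C_c^\infty(Y)$ with $0\le\chi\le1$. Then $\int_Y\chi\psi\psi'\to\varrho\int_Y\chi$, whereas
\[
 \Big|\int_Y(1-\chi)\psi\psi'\Big|\le\frac12\int_Y(1-\chi)(\psi^2+\psi'^2)\longrightarrow\int_Y(1-\chi).
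\]
Letting $\chi$ increase to $1$ shows that $\varrho=c$, whichever subsequence was chosen. The lemma follows on expanding $\langle\Op_h(a)\psi^\pm,\psi^\pm\rangle$.
\end{proof}

\subsection{The Rellich identity}
The next lemma is a local form of the theorem of Christianson, Toth and Zelditch \cite{CTZ}. We include the proof because our quotients need not be compact or smooth.

\begin{lemma}\label{lem:rellich}
Suppose that $f$ satisfies $(h^2\Delta+1)f=0$ and has semiclassical measure $\alpha\mu$. Put $f_0=f|_H$ and $f_1=h\partial_{\mathbf n}f|_H$. For $Q$ as in Proposition \ref{prop:dirichlet},
\[
 \langle Q\Lambda f_0,f_0\rangle_H+\langle Qf_1,f_1\rangle_H\longrightarrow2\alpha\int_H\int_{S^{n-1}}q(y,\eta)\,\xi_0^2\,d\varsigma\,dy .
\]
\end{lemma}

\begin{proof}
Let $(\rho,y)\in\BR\times H$ be Fermi coordinates, in which
\[
 \Delta=\partial_\rho^2+(n-1)\tanh\rho\;\partial_\rho+(\cosh\rho)^{-2}\Delta_H .
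\]
In particular, $h^2\partial_\rho^2f=-\Lambda f_0$ on $H$. Choose $\chi\in C_c^\infty(\BR)$ equal to $1$ near $0$, and put
\[
 \mathcal P=-h^2\Delta-1,\qquad\mathcal A=-i\chi(\rho)\,Q\,h\partial_\rho .
\]
Since $\mathcal Pf=0$, Green's formula on the half-space $\rho>0$ gives
\begin{equation}\label{eq:green}
\begin{split}
 \int_{\rho>0}\frac ih[\mathcal P,\mathcal A]f\cdot\overline f
 &=ih\int_H\big(\partial_\rho(\mathcal Af)\,\overline f-\mathcal Af\,\partial_\rho\overline f\big)\\
 &=-\langle Q\Lambda f_0,f_0\rangle_H-\langle Qf_1,f_1\rangle_H .
\end{split}
\end{equation}

The operator $\frac ih[\mathcal P,\mathcal A]$ is a semiclassical differential operator with compactly supported coefficients. Its principal symbol is $Va$, where $a=\chi(\rho)q(y,\eta)\xi_0$ and $V$ is the Hamiltonian vector field of the principal symbol of $\mathcal P$. By elliptic regularity, $\frac ih[\mathcal P,\mathcal A]f$ is bounded in $L^2$. The limiting mass of $f$ on a fixed compact part of $\{|\rho|\le\epsilon\}$ is $O(\epsilon)$. We may therefore approximate the indicator function of $\{\rho>0\}$ by smooth functions, and conclude that the left side of \eqref{eq:green} tends to $\alpha\int_{\rho>0}Va\,d\mu$. Finally, $V$ preserves $\mu$ and $V\rho=2\xi_0$, so the divergence theorem gives
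\[
 \int_{\rho>0}Va\,d\mu=-2\int_H\int_{S^{n-1}}q(y,\eta)\,\xi_0^2\,d\varsigma\,dy .\qedhere
\]
\end{proof}

\subsection{Proofs of Proposition \ref{prop:dirichlet} and Theorem \ref{thm:general}}
The reflection fixes $H$ pointwise and reverses its normal. Thus on $H$ we have
\[
 \psi^+=\psi,\qquad\partial_{\mathbf n}\psi^+=0,\qquad\psi^-=0,\qquad\partial_{\mathbf n}\psi^-=\partial_{\mathbf n}\psi .
\]
Applying Lemma \ref{lem:rellich} to $\psi^+$, with the value $\alpha=(1+c)/2$ from Lemma \ref{lem:parts}, proves Proposition \ref{prop:dirichlet}. Applying it to $\psi^-$, with $Q=w$ and $\alpha=(1-c)/2$, proves the first assertion of Theorem \ref{thm:general}, because $\int\xi_0^2\,d\varsigma=1/n$.

For the second assertion, write $u=\psi|_H$. Fix an integer $d\ge1$ and let $p(x)=1-(1-x)^d$. This polynomial is divisible by $x$, so both $w\,p(\Lambda)$ and $p(\Lambda)\,w\,p(\Lambda)$ have the form $Q\Lambda$. We multiply the pointwise inequality $u^2\ge2u\,p(\Lambda)u-(p(\Lambda)u)^2$ by $w$, integrate over $H$, and apply Proposition \ref{prop:dirichlet} to both terms. This gives
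\begin{align*}
 \liminf\int_Hwu^2&\ge(1+c)\int_Hw\cdot\int_{S^{n-1}}\big(2p(\xi_0^2)-p(\xi_0^2)^2\big)\,d\varsigma\\
 &=(1+c)\int_Hw\cdot\int_{S^{n-1}}\big(1-|\eta|^{4d}\big)\,d\varsigma .
\end{align*}
The last integral tends to $1$ as $d\to\infty$, which completes the proof. \qed

\section{Bounds near the glancing frequency}\label{sec:glancing}

It remains to prove Proposition \ref{prop:I}. For $\tau,x\in\BR$, put
\[
 \Phi_\tau(x)=\int_\BR b(s)\phi(s)P(ie^s,x)^{1/2+i\tau}\,ds,\qquad
 \mathcal J_\tau(g)=\frac1\pi\int_\BR\Phi_\tau(gx)|g'(x)|^{1/2+i\tau}\,\overline{\Phi_\tau(x)}\,dx .
\]
By \eqref{eq:spherical}, $\mathcal J_\tau(g)$ is the integral of $\varphi_\tau(g^{-1}ie^s,ie^{s'})$ against $b\phi(s)\overline{b\phi(s')}$. In particular $\mathcal J_\tau=\mathcal J_{-\tau}$. Applying \eqref{eq:inversion} to $k*k$, we obtain
\begin{equation}\label{eq:IJ}
 I(\phi,g)=\frac1{2\pi}\int_0^\infty\widetilde k(\tau)^2\,\mathcal J_\tau(g)\,\tau\tanh(\pi\tau)\,d\tau .
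\end{equation}
Note that $|\mathcal J_\tau(g)|\le\|\Phi_\tau\|_2^2$, and that $\widetilde k(\tau)\ll(1+|\tau-t|)^{-A}$ for $\tau\ge0$.

\subsection{The norm of $\Phi_\tau$}
For $x=\pm e^y$ we have $P(ie^s,x)=e^{-y}/(2\cosh(s-y))$. Setting $K_\tau(y)=(2\cosh y)^{-1/2-i\tau}$, we find that
\begin{equation}\label{eq:plancherel}
 \|\Phi_\tau\|_2^2=2\|(b\phi)*K_\tau\|_2^2=\frac1\pi\int_\BR|\widehat{b\phi}(\nu)|^2|\widehat{K_\tau}(\nu)|^2d\nu .
\end{equation}
The transform of $K_\tau$ is a beta integral, which also appears in \cite{Rez}:
\[
 \widehat{K_\tau}(\nu)=\frac{\Gamma(\frac14+\frac i2(\tau+\nu))\,\Gamma(\frac14+\frac i2(\tau-\nu))}{2\,\Gamma(\frac12+i\tau)} .
\]
Its modulus is even in $\tau$, and Stirling's formula gives
\begin{equation}\label{eq:stirling}
 |\widehat{K_\tau}(\nu)|^2\ll(1+|\tau+\nu|)^{-1/2}(1+|\tau-\nu|)^{-1/2}e^{-\pi\max(0,|\nu|-|\tau|)} .
\end{equation}

Suppose that $\widehat\phi$ vanishes outside $S_\beta$. For $\nu'\in S_\beta$ we have $(1+|t+\nu'|)(1+|t-\nu'|)\ge t\beta$. Hence \eqref{eq:stirling} implies that, for all $\nu\in\BR$ and $\tau\ge0$,
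\[
 |\widehat{K_\tau}(\nu)|\ll(t\beta)^{-1/4}(1+|\tau-t|)^{1/2}(1+|\nu-\nu'|)^{1/2}.
\]
Now $\widehat{b\phi}=\frac1{2\pi}\widehat b*\widehat\phi$, and $(1+|\nu|)^{1/2}\widehat b(\nu)$ is integrable. Young's convolution inequality and \eqref{eq:plancherel} therefore give
\begin{equation}\label{eq:norm}
 \|\Phi_{\pm\tau}\|_2^2\ll(t\beta)^{-1/2}(1+|\tau-t|).
\end{equation}
Inserting this in \eqref{eq:IJ} yields $I(\phi,g)\ll t(t\beta)^{-1/2}$, which is part (1).

Suppose instead that $\widehat\phi$ vanishes outside $[R,2R]$, where $R\ge2t$. By \eqref{eq:stirling} we always have $\|\Phi_\tau\|_2\ll1$, so the range $|\tau-t|\ge R/8$ contributes $O(R^{-A})$ to \eqref{eq:IJ}. For the other $\tau$, the range $\nu\le7R/8$ contributes $O(R^{-A})$ to \eqref{eq:plancherel}, by the rapid decay of $\widehat b$. In the remaining range $\nu-\tau\ge R/4$, so the right side of \eqref{eq:stirling} is $O(e^{-\pi R/4})$. This proves part (3).

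\subsection{Localization at the endpoints of $\ell$}
We now prove part (2). Choose $0<c_0\le1$ so that, for all $s\in\supp b$ and $x\ne0$,
\[
 \frac{2x^2}{x^2+e^{2s}}\ge c_0\min(x^2,1),\qquad\frac{2e^{2s}}{x^2+e^{2s}}\ge c_0\min(x^{-2},1).
\]
We have
\[
 t\kappa^2=\beta(t/\beta)^{2\delta}\ge t^{2\delta}.
\]
By \eqref{eq:norm} and the decay of $\widetilde k$, the range $|\tau-t|>c_0t\kappa^2/8$ therefore contributes $O(t^{-A})$ to \eqref{eq:IJ}. We assume from now on that $|\tau-t|\le c_0t\kappa^2/8$. If $C$ is large enough, then $\kappa\le1$ and $2\beta\le c_0t\kappa^2/8$. Thus
\begin{equation}\label{eq:close}
 \tau\ge7t/8,\qquad|\nu-\tau|\le c_0t\kappa^2/4\quad\text{for all }\nu\in S_\beta .
\end{equation}

By Fourier inversion,
\[
 \Phi_{\pm\tau}(x)=\frac1{2\pi}\int_{S_\beta}\widehat\phi(\nu)\int_\BR b(s)P(ie^s,x)^{1/2}e^{i\Theta_\pm(s)}\,ds\,d\nu,
\]
where $\Theta_\pm(s)=\nu s\pm\tau\log P(ie^s,x)$. The amplitude $b(s)P(ie^s,x)^{1/2}$ and all its derivatives in $s$ are $O((1+|x|)^{-1})$. The derivatives of the phases are
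\[
 \Theta_+'(s)=\nu-\tau+\frac{2\tau x^2}{x^2+e^{2s}},\qquad\Theta_-'(s)=\nu-\tau+\frac{2\tau e^{2s}}{x^2+e^{2s}} .
\]
Put $Z_\pm=\min(x^{\pm2},1)$, and suppose that $Z_\pm\ge\kappa^2$. Then \eqref{eq:close} shows that $\Theta_\pm'\ge c_0tZ_\pm/2$ on $\supp b$, while every higher derivative of $\Theta_\pm$ is $O(tZ_\pm)$ there. Repeated integration by parts bounds the inner integral by $O((tZ_\pm)^{-A}(1+|x|)^{-1})$. Since $tZ_\pm\ge t^{2\delta}$ and $\|\widehat\phi\|_1\ll t^{1/2}$, we conclude that
\begin{equation}\label{eq:tails}
 \int_{|x|\ge\kappa}|\Phi_\tau(x)|^2dx\ll t^{-A},\qquad\int_{|x|\le1/\kappa}|\Phi_{-\tau}(x)|^2dx\ll t^{-A}.
\end{equation}

Write $g=(g_{ij})\in\Omega$. By \eqref{eq:norm} and the first bound in \eqref{eq:tails}, we have $\mathcal J_\tau(g)\ll t^{-A}$ unless some $x$ satisfies both $|x|\le\kappa$ and $|gx|\le\kappa$. For such an $x$,
\[
 |g_{11}x+g_{12}|\le\kappa\,|g_{21}x+g_{22}|,
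\]
and hence $g_{12}\ll\kappa$. In the same way, the second bound in \eqref{eq:tails} shows that $\mathcal J_{-\tau}(g)\ll t^{-A}$ unless some $x$ satisfies both $|x|\ge1/\kappa$ and $|gx|\ge1/\kappa$, which forces $g_{21}\ll\kappa$. Since $\mathcal J_\tau=\mathcal J_{-\tau}$, we have $\mathcal J_\tau(g)\ll t^{-A}$ as soon as either off-diagonal entry exceeds $C\kappa$ in absolute value, provided $C$ is large enough. Part (2) now follows from \eqref{eq:IJ}. \qed

\begin{thebibliography}{99}

\bibitem{Ali} D. Abou Ali, \emph{On the $L^2$-restriction norm problem for closed geodesics on the modular surface}, arXiv:2211.04983.

\bibitem{CTZ} H. Christianson, J. A. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013), 465--475.

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013), 35--52.

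\bibitem{GRS1} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem{GRS2} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms II}, Amer. J. Math. 139 (2017), 1395--1447.

\bibitem{Hel} S. Helgason, \emph{Groups and geometric analysis}, Math. Surveys Monogr. 83, Amer. Math. Soc., 2000.

\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. (2) 141 (1995), 301--320.

\bibitem{JJ} S. u. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018), 303--318.

\bibitem{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003), 139--183.

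\bibitem{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. (2) 163 (2006), 165--219.

\bibitem{Mar} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016), 463--508.

\bibitem{Rez} A. Reznikov, \emph{Norms of geodesic restrictions for eigenfunctions on hyperbolic surfaces and representation theory}, arXiv:math/0403437.

\bibitem{Sar} P. Sarnak, \emph{Statistical properties of eigenvalues of the Hecke operators}, in: Analytic number theory and Diophantine problems, Progr. Math. 70, Birkh\"auser, 1987, 321--331.

\bibitem{SS} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

\bibitem{Sou} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\BZ)\backslash\BH$}, Ann. of Math. (2) 172 (2010), 1529--1538.

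\bibitem{SZ1} Q. Sun and Q. Zhang, \emph{Quantum variance for Hecke--Maass cusp forms on the vertical geodesic}, arXiv:2610.27454.

\bibitem{SZ2} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.

\bibitem{TZ} J. A. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013), 715--775.

\bibitem{Y1} M. P. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016), 958--1016.

\bibitem{Y2} M. P. Young, \emph{Equidistribution of Eisenstein series on geodesic segments}, Adv. Math. 340 (2018), 1166--1218.

\bibitem{Zel} S. Zelditch, \emph{Note on quantum unique ergodicity}, Proc. Amer. Math. Soc. 132 (2004), 1869--1872.

\bibitem{Zenz} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

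\end{thebibliography}

\end{document}
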